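\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\iy}{\infty}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Asymptotics of determinants of multidimensional Wiener-Hopf operators with a Fisher-Hartwig singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a smooth bounded domain or a convex polytope $\Omega\subset\R^d$, let $W_R(\sigma)$ be the compression to $L^2(R\Omega)$ of the convolution operator with symbol $\sigma$. We find the asymptotics of $\det W_R(\sigma)$, including the constant factor, for sectorial matrix symbols that behave at one point like a homogeneous function of degree $2s>-d$. The result has the form $\exp(\text{polynomial in }R)\,R^\kappa E$ and extends the Fisher-Hartwig formula to every dimension. For the singularity $|\xi|^{2s}$ we compute $\kappa$ for all balls, by means of Bessel operators, and for all smooth domains in dimensions two and three. In the plane $\kappa=-s^3\chi(\Omega)/3$. For $s>0$ and smooth $\Omega$, the constant $E$ is a local factor times the zeta-regularized determinant of the fractional Laplacian. We also expand the heat trace of that operator up to its constant term, which in the plane equals $s^2\chi(\Omega)/6$.
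\end{abstract}

\section{Introduction}

Let $d\ge2$, and let $\Omega\subset\R^d$ be a bounded open set which has a $C^\iy$ boundary or is a convex polytope. For an $N\times N$ matrix function $\sigma$ with $\sigma-I\in L^1(\R^d)$, the {\em truncated Wiener-Hopf operator} $W_R(\sigma)$ acts on $L^2(R\Omega;\C^N)$ by
\[
(W_R(\sigma)u)(x)=u(x)+\int_{R\Omega}(\sigma-I)^\vee(x-y)\,u(y)\,dy,
\]
where $g^\vee(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}g(\xi)\,d\xi$. It differs from the identity by a trace class operator, so it has a determinant.

If $\Omega$ is the unit ball and $\sigma(\xi)=1+b(|\xi|)$, spherical harmonics split $W_R(\sigma)$ into the operators $I+B^\nu_R(b)$ with $\nu=\ell+d/2-1$, $\ell\ge0$. Here $B_R^\nu(b)$ is the {\em truncated Bessel operator} on $L^2[0,R]$, whose kernel is
\[
\int_0^\iy t\sqrt{xy}\,J_\nu(xt)J_\nu(yt)\,b(t)\,dt .
\]
Basor and Ehrhardt \cite{BE} found the asymptotics of its determinant for fixed $\nu$ and a sufficiently smooth nonvanishing symbol. We treat the whole operator $W_R(\sigma)$, on a general domain, and we allow the symbol to have a zero, a pole or a discontinuity at one point.

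We call $\sigma$ a {\em Fisher-Hartwig symbol} if
\begin{equation}\label{FH}
\sigma(\xi)=|\xi|^{2s}\,\tau(|\xi|,\xi/|\xi|),\qquad s>-d/2,
\end{equation}
and the following conditions hold:
\begin{itemize}
\item[(i)] $\tau$ is a $C^\iy$ matrix function on $[0,\iy)\times S^{d-1}$;
\item[(ii)] for some $\alpha\in(-\pi/2,\pi/2)$, the Hermitian part $\Re(e^{i\alpha}\tau)$ is positive definite everywhere;
\item[(iii)] $\sigma-I$ and all its derivatives decay rapidly at infinity.
\end{itemize}
The {\em principal part} of $\sigma$ is $\sigma_*(\xi)=|\xi|^{2s}\tau(0,\xi/|\xi|)$.

Suppose that $\partial\Omega$ is smooth. At $p\in\partial\Omega$ choose an orthonormal frame whose last vector is the inner normal, and write $\Omega$ near $p$ as $\{y_d>f(y')\}$. A function of $\Omega$ is {\em local of weight $j$} if it is the integral over $\partial\Omega$ of a polynomial in the derivatives $\partial^\gamma f(0)$, $|\gamma|\ge2$, which is homogeneous of degree $j$ when $\partial^\gamma f$ is given the degree $|\gamma|-1$. The coefficients are bounded functions of the frame. They may depend on the symbol, but not on $\Omega$. In the plane, a local function of weight one is the integral of the curvature times a function of the normal. It is therefore a multiple of the degree of the Gauss map, which is the Euler characteristic $\chi(\Omega)$.

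Our main results are the following two theorems.

\begin{theorem}\label{t1}
Let $\sigma$ be a Fisher-Hartwig symbol. There are constants $C_0,\dots,C_{d-1}$, $\kappa$, $E\ne0$ and $\delta>0$ such that, as $R\to\iy$,
\begin{equation}\label{main}
\det W_R(\sigma)=\exp\Big(\sum_{k=0}^{d-1}C_kR^{d-k}\Big)\,R^{\kappa}\,E\,\big(1+O(R^{-\delta})\big).
\end{equation}
Here $C_0=(2\pi)^{-d}|\Omega|\int\tr\log\sigma\,d\xi$, and $\kappa$ depends only on $\sigma_*$ and $\Omega$.

If $\partial\Omega$ is smooth, then $C_k$ is local of weight $k-1$ for $k\ge1$, and $\kappa$ is local of weight $d-1$. Moreover $E=e^{L}\,\mathcal D(\sigma_*,\Omega)$, where $L$ is local of weight $d-1$ and $\mathcal D$ depends only on $\sigma_*$ and $\Omega$.
\end{theorem}

\begin{theorem}\label{t2}
Let $N=1$ and $\sigma_*(\xi)=|\xi|^{2s}$ with $s>-d/2$.
\begin{itemize}
\item[(a)] If $\Omega$ is a ball, then $\kappa=\int_0^sP(u)\,du$, where
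\[
P(s)=(-1)^{d-1}\,\frac{2s}{d!}\,\prod_{j=1}^{d-1}\Big(s-\frac d2+j\Big).
\]
\item[(b)] If $d=2$ and $\partial\Omega$ is smooth, then $\kappa=-\frac{1}{3}s^3\chi(\Omega)$.
\item[(c)] If $d=3$ and $\partial\Omega$ is smooth, with principal curvatures $k_1,k_2$, then
\[
\kappa=\Big(\frac{s^4}{12}-\frac{s^2}{24}\Big)\chi(\Omega)-\frac{s^2}{256\pi}\int_{\partial\Omega}(k_1-k_2)^2\,dS .
\]
\end{itemize}
\end{theorem}

For $d=1$ the expression in (a) reduces to the classical Fisher-Hartwig exponent $s^2$.

The factor $\mathcal D$ has a spectral meaning. Let $s>0$, and let $\sigma_*$ be homogeneous of degree $2s$, and smooth and positive definite away from the origin. Denote by $A$ the selfadjoint operator on $L^2(\Omega;\C^N)$ obtained by closing the form $(2\pi)^{-d}\int(\sigma_*\hat u,\hat u)\,d\xi$ on $C_c^\iy(\Omega)$. For $\sigma_*=|\xi|^{2s}$ this is the restricted fractional Laplacian $(-\Delta)^s_\Omega$.

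\begin{theorem}\label{t3}
There are constants $h_0,\dots,h_d$ and $\delta>0$ such that
\[
\trace e^{-tA}=\sum_{k=0}^{d}h_k\,t^{(k-d)/2s}+O(t^\delta)\quad\mbox{as }t\to0,\qquad h_d=-\frac{\kappa}{2s}.
\]
The function $\zeta(z)=\trace A^{-z}$ continues meromorphically to $\Re z>-\delta$ and is regular at $0$. If $\partial\Omega$ is smooth, then $h_k$ is local of weight $k-1$ for $k\ge1$, and in Theorem \ref{t1} one can take $\mathcal D=\det_\zeta A:=e^{-\zeta'(0)}$.
\end{theorem}

For a smooth planar domain and $\sigma_*=|\xi|^{2s}$, $s>0$, we thus obtain
\begin{align*}
\det W_R(\sigma)&\sim e^{C_0R^2+C_1R}\,\big(c_\sigma R^{-s^3/3}\big)^{\chi(\Omega)}\,{\det}_\zeta(-\Delta)_\Omega^s,\\
\trace e^{-t(-\Delta)^s_\Omega}&=h_0t^{-1/s}+h_1t^{-1/2s}+\frac{s^2}{6}\,\chi(\Omega)+O(t^\delta),
\end{align*}
with $c_\sigma$ independent of $\Omega$. In particular, the spectrum of the fractional Laplacian on a connected smooth planar domain determines the number of holes.

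The case $s=0$ covers symbols with a direction-dependent limit, such as the Fermi projection of the massless Dirac operator with a smooth momentum cutoff.

\begin{corollary}\label{c4}
Let the matrix function $a$ be smooth in polar coordinates and decay rapidly with all its derivatives. Let $F$ be analytic near the closed convex hull of the numerical ranges of the matrices $a(\xi)$, with $F(0)=0$. Then, for certain constants $b_k$, $b$ and $\delta>0$,
\[
\trace F\big(W_R(I+a)-I\big)=\sum_{k=0}^{d}b_kR^{d-k}+b\log R+O(R^{-\delta}).
\]
\end{corollary}

The proofs are completed in Section \ref{s6}.

In one dimension, formulas of the type (\ref{main}) were conjectured for Toeplitz determinants by Fisher and Hartwig \cite{FH}. They were proved in increasing generality by Widom, Basor, B\"ottcher and Silbermann, Ehrhardt, and Deift, Its and Krasovsky; see \cite{Eh,DIK}. The Wiener-Hopf case is treated in \cite{BW,Ko}. For a single Bessel operator, Gorbunov \cite{Go} found the exact remainder in the formula of \cite{BE}, and Belitsky and Korchemsky \cite{BK} conjectured a Fisher-Hartwig version.

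In higher dimensions and for smooth nonvanishing symbols, two terms go back to Kac \cite{Kac} and Widom \cite{W60}, the third to Roccaforte \cite{Ro}, and the complete expansion to Widom \cite{W85}. It contains no logarithm. Jumps along hypersurfaces produce a term $R^{d-1}\log R$ \cite{So} and are a different problem. For point singularities, the closest results that we know are of two kinds. For discrete Laplacians on planar polygonal regions the logarithmic and constant terms are known \cite{DD,Ke,IK}. For the massless Dirac symbol on a cube, Bollmann \cite{Bo} obtained $d$ terms with an error $O(\log R)$, and the logarithmic term for polynomials $F$ of degree at most three.

For $0<s<1$, two terms of the heat trace of $(-\Delta)^s_\Omega$ were found by Ba\~nuelos and Kulczycki \cite{BaKu}; see also \cite{BKS,FG}. To our knowledge no further term was known. For $s=1$ our values of $h_2$ and $h_3$ agree with the classical ones \cite{MS,BG}, which are not used in the proof. Polynomials similar to $P$ occur in physics for conformal powers of the Laplacian on closed spheres \cite{DiDo}.

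Theorem \ref{t1} cannot be obtained for the ball by multiplying fixed-$\nu$ formulas, since parameters $\nu$ of order $R$ contribute. Instead we smooth the symbol at a scale $\mu$ and differentiate with respect to $\mu$, as in the flow equations of the renormalization group \cite{We}. After rescaling, the derivative is a trace for a smooth symbol on $\mu R\Omega$. The main step is an expansion of this trace that is uniform in $\mu$. Its constant term, integrated against $d\mu/\mu$ from $1/R$ to $1$, produces $\kappa\log R$.

We do not treat several singular points, complex $s$, or lattice operators, and we do not evaluate the local factor $e^L$ in closed form.

\section{Operator theoretic preliminaries}\label{s2}

We write $\br\xi=(1+|\xi|^2)^{1/2}$. The Fourier multiplier with symbol $a$ is denoted by $\Op(a)$, and $\br D^t=\Op(\br\xi^t)$. The letters $C,c,\delta$ stand for positive constants that may change from line to line.

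A smooth matrix function $a$ is called {\em regular} if there are a positive weight $w$ with $w(0)=1$, a real $\alpha$, and constants $K,K_\gamma$ such that
\begin{gather*}
w(\xi)\le K\Big(\frac{\br\xi}{\br\eta}+\frac{\br\eta}{\br\xi}\Big)^Kw(\eta),\\
\Re(e^{i\alpha}a)\ge K^{-1}w,\qquad |\partial^\gamma a|\le K_\gamma\, w\,\br\xi^{-|\gamma|}.
\end{gather*}
A family of pairs $(a,g)$, with $a$ regular and $g$ a Schwartz matrix function, is {\em bounded} if $K$, the $K_\gamma$ and all Schwartz seminorms of $g$ are bounded on it. The weight may vary within the family. {\em All estimates in Sections \ref{s2} and \ref{s3} are uniform on bounded families.}

Let $H_w$ be the space with norm $\|u\|_w=\|\Op(\sqrt w)u\|_{L^2}$. Its dual is $H_{1/w}$. For integers $m\ge0$ put $\|u\|_{w,m}=\|\br x^mu\|_w$. We use two standard facts.

\begin{itemize}
\item[(P1)] An operator that is bounded on every Sobolev space $H^t$ is bounded on $H_w$ and on $H_{1/w}$.
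\end{itemize}
Indeed, its blocks between the $i$th and $j$th dyadic frequency shells have norm $O(2^{-t|i-j|})$ for all $t$, while $w$ changes by a factor $O(2^{K|i-j|})$. This applies to multiplication by a function that is bounded together with all its derivatives. In particular, $\|u\|_{w,m}$ is equivalent to $\sum_{|\gamma|\le m}\|x^\gamma u\|_w$.

\begin{itemize}
\item[(P2)] Let $l\ge0$, and let the scalar function $\varphi_i$ and all its derivatives be $O(\br x^{m_i})$. Then $\br D^l[\varphi_1,[\dots[\varphi_l,\Op(a)]\dots]]$ is bounded from the norm $\|\cdot\|_{w,m+m_1+\dots+m_l}$ to the norm $\|\cdot\|_{1/w,m}$. The same holds with $\partial_d^l$ in place of $\br D^l$.
\end{itemize}
This follows from the composition and $L^2$ boundedness theorems for the metric $dx^2+d\xi^2/\br\xi^2$ \cite[Sections 18.5, 18.6]{Ho}, because each commutator gains a factor $\br\xi^{-1}$. For this purpose $w$ can be replaced by the equivalent smooth weight $\tr\Re(e^{i\alpha}a)$.

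For an open set $V$, let $H_w(V)$ be the closure of $C_c^\iy(V)$ in $H_w$. By the Lax-Milgram theorem, for each $f\in H_{1/w}$ there is a unique $u\in H_w(V)$ with $\Op(a)u=f$ in $V$, and $\|u\|_w\le K\|f\|_{1/w}$. We write $u=G_V(a)f$, or briefly $G_Vf$. If $V$ and $V'$ agree near the support of $\varphi\in C_c^\iy$, uniqueness gives
\begin{equation}\label{cut}
\varphi\, G_Vf=G_{V'}\big(\varphi f+[\Op(a),\varphi]G_Vf\big).
\end{equation}

\subsection{Locality and regularity}

\begin{lemma}\label{loc}
For all open sets $V,V'$ and all $m$ the following holds.
\begin{itemize}
\item[(a)] $\|G_Vf\|_{w,m}\le C_m\|f\|_{1/w,m}$.
\item[(b)] If $V$ and $V'$ agree in the ball $|x|<\rho$, then
\[
\|G_Vf-G_{V'}f\|_w\le C_m\br\rho^{-m}\|f\|_{1/w,m}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a): We have $e^{i\eta\cdot x}G_V(a)f=G_V(a(\cdot-\eta))\,e^{i\eta\cdot x}f$. Near $\eta=0$ the operator on the right is smooth in $\eta$ in the operator norm, with bounds independent of $V$. Differentiate up to $m$ times at $\eta=0$.

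(b): We may assume $\rho\ge1$. Let $\varphi$ be a dilate of a fixed cutoff, equal to $1$ for $|x|<\rho/2$ and supported in $|x|<\rho$. Put $u=G_Vf$ and $\varphi'=1-\varphi$. By (\ref{cut}),
\[
u-G_{V'}f=\varphi'u+G_{V'}\big(\varphi'\Op(a)u-\Op(a)\varphi'u-\varphi'f\big).
\]
By (P1), $\|\varphi'v\|_w\le C_m\rho^{-m}\|v\|_{w,m}$, and likewise for $1/w$. It remains to apply (a), and (P2) with $l=0$.
\end{proof}

We say that $V$ is a {\em cone set} if there is a basis $v_1,\dots,v_d$ with $V+tv_i\subset V$ for all $t\ge0$. Examples are $\R^d$ and the region above a Lipschitz graph. The next proof uses multipliers that preserve supports, a device familiar from \cite{Es}.

\begin{lemma}\label{reg}
There is $\delta\in(0,1)$ such that for every cone set $V$
\[
\|\br D^\delta G_Vf\|_w\le C\|\br D^\delta f\|_{1/w},
\]
where $C$ depends on $V$ only through the basis. For $V=r\Omega$, $r>0$, the inequality holds with $C(1+1/r)^C$ in place of $C$.
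\end{lemma}
\begin{proof}
Let $v$ be one of the basis vectors and put $\lambda(\xi)=(1+iv\cdot\xi)^\delta$. The operator $\Op(1/\lambda)$ is an average of the translations by $tv$, $t\ge0$, with respect to a gamma distribution. Hence it preserves $H_w(V)$.

Since $|\bar\lambda/\lambda-1|\le\pi\delta$, the form with symbol $a\bar\lambda/\lambda$ is coercive for small $\delta$. Let $u'\in H_w(V)$ solve the corresponding equation with right side $\Op(\bar\lambda)f$. Testing it against $\Op(1/\lambda)\varphi$, $\varphi\in C_c^\iy(V)$, shows that $\Op(1/\lambda)u'=G_Vf$. Therefore
\[
\|\Op(\lambda)G_Vf\|_w=\|u'\|_w\le C\|\br D^\delta f\|_{1/w}.
\]
Summation over the basis gives the first assertion.

Cover $\overline\Omega$ by finitely many balls in each of which $\Omega$ agrees with a cone set. Dilate a subordinate partition of unity by $r$. The second assertion now follows from the first, (\ref{cut}), and (P2) with $l=1$.
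\end{proof}

\subsection{Traces and relative determinants}

Let $V=r\Omega$. The maps $u\mapsto\hat u(\xi)$ are bounded on $H_w(V)$, with norms growing at most polynomially in $\xi$. Hence $G_V(a)\Op(g)$ is a trace class operator on $H_w(V)$ if $g$ is a Schwartz function, or is integrable with compact support. For $g$ supported in a fixed ball, its trace norm is $O(\|g\|_{L^1})$ at fixed $r$. We put
\begin{gather*}
\Phi(r;a,g)=\trace G_{V}(a)\Op(g),\\
\Delta_r(a+g:a)=\det\big(I+G_{V}(a)\Op(g)\big).
\end{gather*}
If this determinant is nonzero, the form with symbol $a+g$ is invertible on $H_w(V)$, and the same definitions apply with $a+g$ in place of $a$. Then $\Delta_r(a'':a)=\Delta_r(a'':a')\Delta_r(a':a)$, and along a differentiable path of such symbols
\begin{equation}\label{dlog}
\partial_t\log\Delta_r(a_t:a)=\Phi(r;a_t,\partial_ta_t).
\end{equation}
Also $\Delta_r(\sigma:I)=\det W_r(\sigma)$.

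Now let $g$ be a Schwartz function. Fix a large $M$, depending on $d$ and $K$. Let $e_j$ and $e_j'$ be the columns of $(\br\xi^Mg)^\vee$ and $(\br\xi^{-M}I)^\vee$. They decay rapidly, together with as many derivatives as we shall need. Denote their translates by $x$ by $e_{j,x}$ and $e'_{j,x}$. Since $\Op(g)u=\sum_j\int(u,e'_{j,x})e_{j,x}\,dx$, we have
\begin{equation}\label{q}
\Phi(r;a,g)=\int_{\R^d}q(r\Omega-x)\,dx,\qquad q(V)=\sum_j(G_Ve_j,e_j').
\end{equation}
The function $q$ is bounded, $q(\emptyset)=0$, and $q(\R^d)=(2\pi)^{-d}\int\tr(a^{-1}g)\,d\xi$. By Lemma \ref{loc},
\begin{equation}\label{qloc}
q(V)-q(V')=O(\br\rho^{-\iy})\quad\mbox{if $V$ and $V'$ agree in }|x|<\rho .
\end{equation}
Let $\varphi\in C_c^\iy$ equal $1$ near $\overline\Omega$, and put $\varphi_r=\varphi(\cdot/r)$. Then
\begin{equation}\label{insert}
q(r\Omega-x)=\sum_j\big(G_{r\Omega}\,\varphi_re_{j,x},\ \varphi_re'_{j,x}\big).
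\end{equation}

\begin{lemma}\label{small}
If $w\ge\br\xi^{-2s_0}$ with $0\le s_0<d/2$, then $\Phi(r;a,g)=O(r^{d-2s_0})$ for $r\le1$.
\end{lemma}
\begin{proof}
The $H_{1/w}$ norms of the functions in (\ref{insert}) are at most their $H^{s_0}$ norms. By scaling, these are $O(r^{d/2-s_0}\br x^{-d})$.
\end{proof}

\section{The local approach}\label{s3}

The following expansion does not require a transmission condition or a fixed order of the symbol.

\begin{proposition}\label{exp}
Uniformly on bounded families,
\[
\Phi(r;a,g)=\sum_{k=0}^dc_k(a,g)\,r^{d-k}+O(r^{-1}),\qquad r\ge1,
\]
with bounded coefficients, and $c_0=|\Omega|\,q(\R^d)$. If $\partial\Omega$ is smooth and $k\ge1$, then $c_k$ is local of weight $k-1$. If moreover $a$ and $g$ are radial, the coefficients of its density do not depend on the frame.
\end{proposition}

Each $c_k$ is a uniform limit of expressions in $\Phi$ and the preceding coefficients. So if $(a,g)$ depends continuously or analytically on a parameter within a bounded family, then $c_k(a,g)$ does too. We prove the proposition separately for the two classes of domains.

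\subsection{Smooth domains}\label{s31}

In a ball of fixed radius about $p\in\partial\Omega$, write $\Omega$ as $\{y_d>f(y')\}$ with $f(0)=0$ and $\nabla f(0)=0$. We can take $f$ from a bounded subset of $C_c^\iy(\R^{d-1})$. For $0\le\eps\le1$ put
\[
f_\eps(y')=\eps^{-1}f(\eps y')=\int_0^1y'\cdot\nabla f(\theta\eps y')\,d\theta,\qquad V_\eps=\{y_d>f_\eps(y')\}.
\]
With $n$ the inner normal at $p$, define
\[
Q(\eps,p,t)=q(V_\eps-tn)-q(\R^d)\one_{t>0}.
\]
The functions $f_\eps$ are uniformly Lipschitz, so $Q=O(\br t^{-\iy})$ by (\ref{qloc}).

Subtract $q(\R^d)\one_{r\Omega}(x)$ from the integrand in (\ref{q}). By (\ref{qloc}), the points at distance more than $cr$ from $r\partial\Omega$ then contribute $O(r^{-\iy})$. The other points have the form $x=rp+tn$. For them we may replace $r\Omega-x$ by $V_{1/r}-tn$, with an error of the same size. Thus, with $\eps=1/r$ and up to $O(r^{-\iy})$,
\begin{equation}\label{tube}
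\Phi=r^d|\Omega|\,q(\R^d)+r^{d-1}\int_{\partial\Omega}\int_\R Q(\eps,p,t)\det\big(I-\eps tf''(0)\big)\,dt\,dS .
\end{equation}

We show that $Q$ is smooth in $\eps$. Put $(U_\eps u)(y)=u(y',y_d+f_\eps(y'))$. This operator is unitary on $L^2$. The function $\nabla f_\eps$ and all its derivatives are uniformly bounded, and $f_\eps(0)=0$. By (P1), $U_\eps^{\pm1}$ is therefore uniformly bounded in each of the norms $\|\cdot\|_{w,m}$ and $\|\cdot\|_{1/w,m}$. Put
\[
A_\eps=U_\eps\Op(a)U_\eps^{-1},\qquad G^\eps=U_\eps G_{V_\eps}U_\eps^{-1}.
\]
Then $G^\eps$ is the solution operator for $A_\eps$ on the fixed half-space $V_0$. It satisfies the bounds of Lemma \ref{loc}(a), and
\begin{equation}\label{res}
G^\eps-G^{\eps'}=-G^\eps(A_\eps-A_{\eps'})G^{\eps'}.
\end{equation}

We have $\partial_\eps U_\eps=U_\eps(\partial_\eps f_\eps)\partial_d$, and $\partial_d$ commutes with $\Op(a)$ and with functions of $y'$. Hence, on Schwartz functions, $\partial_\eps^kA_\eps$ is a linear combination of the operators
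\[
U_\eps\,\partial_d^l\,[\partial_\eps^{j_1}f_\eps,[\dots[\partial_\eps^{j_l}f_\eps,\Op(a)]\dots]]\,U_\eps^{-1},
\]
with $j_i\ge1$ and $j_1+\dots+j_l=k$. The function $\partial_\eps^jf_\eps$ and all its $y'$-derivatives are $O(\br{y'}^{j+1})$. By (P2), $\partial_\eps^kA_\eps$ is bounded from $\|\cdot\|_{w,m+2k}$ to $\|\cdot\|_{1/w,m}$. Thus differentiation costs decay but no smoothness. By (\ref{res}), $G^\eps$ can be differentiated any number of times with a finite loss of decay. Since
\[
q(V_\eps-tn)=\sum_j\big(G^\eps U_\eps e_{j,tn},\ U_\eps e'_{j,tn}\big),
\]
the $\eps$-derivatives of $Q$ of order at most $d+1$ exist and are $O(\br t^C)$. On $[0,1]$ we have the interpolation inequality
\begin{equation}\label{interp}
\|F^{(j)}\|_\iy\le C\,\|F\|_\iy^{1-j/(d+1)}\,\|F\|_{C^{d+1}}^{j/(d+1)}.
\end{equation}
It shows that the derivatives of order at most $d$ are $O(\br t^{-\iy})$. Taylor's formula in (\ref{tube}), with remainder $O(\eps^d)$, gives the expansion.

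At $\eps=0$ we have $U_0=I$, and $\partial_\eps^jf_\eps$ is a polynomial in $y'$ that depends linearly on the derivatives of $f$ of order $j+1$ at $0$. So the coefficient of $\eps^{k-1}$ in the inner integral of (\ref{tube}) is a polynomial of weight $k-1$ in the derivatives of $f$. Its coefficients are determined by $a$ and $g$, written in the frame at $p$. This proves the proposition for smooth domains. \qed

\subsection{Convex polytopes}

Let $\Omega=\bigcap_i\{x:n_i\cdot x+\beta_i>0\}$ with unit vectors $n_i$, and put $t_i=n_i\cdot x+r\beta_i$. For sets of indices $J$ and $S$ define
\[
q_J=q\Big(\bigcap_{i\in J}\{y:n_i\cdot y+t_i>0\}\Big),\qquad
Q_S=\sum_{J\subset S}(-1)^{|S\setminus J|}q_J\prod_{i\in S\setminus J}\one_{t_i>0}.
\]
Inclusion and exclusion give
\[
q(r\Omega-x)=\sum_SQ_S\prod_{i\notin S}\one_{t_i>0}.
\]
By (\ref{qloc}), $q_{J\cup\{i\}}-\one_{t_i>0}\,q_J=O(\br{t_i}^{-\iy})$. So $Q_S$ is a rapidly decaying function of $t_S=(t_i)_{i\in S}$. We integrate each summand over $x$.

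Suppose that the facets indexed by $S$ have no common point. By homogeneity and compactness, $|t_S|\ge c(r+|x|)$ whenever $t_i\ge0$ for all $i\notin S$. The integral is then $O(r^{-\iy})$.

Otherwise let $x_0$ be a common point, or any point of $\Omega$ if $S$ is empty. Write $x=rx_0+z+y$, with $z$ in the span of the $n_i$, $i\in S$, and $y$ in its orthogonal complement, of dimension $l$. Then $Q_S$ depends only on $z$ and decays rapidly. The integral over $y$ equals $r^lv(z/r)$, where $v(z)=O(\br z^l)$ is the volume of the polytope
\[
\{y:\ n_i\cdot(x_0+z+y)+\beta_i>0\mbox{ for all }i\notin S\}.
\]
This volume is a polynomial of degree at most $l$ on each cell of a finite polyhedral subdivision of the $z$-space. Near $z=0$ the cells are cones. Hence for $|z|<cr$ the quantity $r^lv(z/r)$ is a polynomial in $r$ of degree at most $l$, with coefficients $O(\br z^l)$. Integration against $Q_S$ yields a polynomial in $r$, up to $O(r^{-\iy})$. Only $S=\emptyset$ contributes to $r^d$. \qed

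\subsection{Smooth symbols}

As a first application we recover the part of Widom's expansion \cite{W85} that we need.

\begin{corollary}\label{widom}
Let $a$ be regular with $w=1$ and $|\alpha|<\pi/2$, and let $a-I$ be a Schwartz function. Then
\[
\log\det W_R(a)=\sum_{k=0}^dC_k(a)R^{d-k}+O(R^{-1}),
\]
where $C_k(a)=\int_0^1c_k(I+t(a-I),\,a-I)\,dt$.
\end{corollary}
\begin{proof}
The pairs under the integral form a bounded family. Apply (\ref{dlog}) and Proposition \ref{exp}.
\end{proof}

\section{Asymptotic analysis}\label{s4}

For later use we allow an arbitrary order at infinity. In this section $\sigma$ has the form (\ref{FH}) and satisfies (i) and (ii). In place of (iii) we assume that, for some $s'>-d/2$ and all $|\xi|\ge1$,
\[
|\partial^\gamma\sigma|\le C_\gamma|\xi|^{2s'-|\gamma|},\qquad \Re(e^{i\alpha}\sigma)\ge c\,|\xi|^{2s'}.
\]
A Fisher-Hartwig symbol has $s'=0$. The estimates below are uniform when $s$, $s'$ and $\alpha$ stay in compact subsets of their ranges and the bounds on $\tau$ and $\sigma$ are uniform.

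Fix two smooth radial functions. The first, $[\xi]$, is positive, equals $1$ near the origin, and equals $|\xi|$ for $|\xi|\ge1$. The second, $\psi$, takes values in $[0,1]$, equals $1$ near the origin, and vanishes for $|\xi|\ge1$. For $0\le\mu\le1$ put $\tau_\mu(\xi)=\tau(\mu|\xi|,\xi/|\xi|)$ and
\begin{align*}
a_\mu&=[\xi]^{2s}\big((1-\psi)\tau_\mu+\psi I\big),\\
g_\mu&=2s\big(1-\xi\cdot\nabla\log[\xi]\big)a_\mu+[\xi]^{2s}(\xi\cdot\nabla\psi)(\tau_\mu-I).
\end{align*}
The function $g_\mu$ is supported in the unit ball. The pairs $(a_\mu,g_\mu)$, $0\le\mu\le1$, form a bounded family, with the weights
\[
w_\mu=\br\xi^{2s}\br{\mu\xi}^{2(s'-s)}\ge\br\xi^{-2s_0},\qquad s_0=\max(0,-s,-s')<d/2 .
\]
The pair $(a_0,g_0)$ depends only on $\sigma_*$.

For $\mu>0$ the {\em smoothed symbol} is $\sigma_\mu(\xi)=\mu^{2s}a_\mu(\xi/\mu)$. It equals $\sigma$ for $|\xi|\ge\mu$, and
\[
\|\sigma_\mu-\sigma\|_{L^1}=O(\mu^{d+2s}),\qquad \mu\partial_\mu\sigma_\mu(\xi)=\mu^{2s}g_\mu(\xi/\mu).
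\]
Write $\Phi(r;\mu)=\Phi(r;a_\mu,g_\mu)$ and $c_k(\mu)=c_k(a_\mu,g_\mu)$. By (\ref{dlog}) and a dilation,
\begin{equation}\label{flow}
\mu\partial_\mu\log\Delta_R(\sigma_\mu:\sigma_1)=\Phi(\mu R;\mu).
\end{equation}
Define
\begin{equation}\label{Psi}
\Psi(r;\mu)=\Phi(r;\mu)-\sum_{k<d}c_k(\mu)r^{d-k}-c_d(\mu)\one_{r>1}.
\end{equation}
Lemma \ref{small} and Proposition \ref{exp} give, uniformly in $\mu$,
\begin{equation}\label{Psib}
|\Psi(r;\mu)|\le C(r+1/r)^{-\delta},\qquad r>0 .
\end{equation}

\begin{lemma}\label{holder}
There is $\delta>0$ such that
\[
|c_k(\mu)-c_k(0)|\le C\mu^\delta,\qquad |\Psi(r;\mu)-\Psi(r;0)|\le C\mu^\delta(r+1/r)^{-2\delta}.
\]
If $\partial\Omega$ is smooth, the boundary densities of the $c_k(\mu)$ also converge at a power rate as $\mu\to0$.
\end{lemma}
\begin{proof}
The functions $\partial_\mu g_\mu$ are bounded in the Schwartz space, and
\[
|\mu\partial_\mu a_\mu|\le C\min(1,\mu\br\xi)\,w_\mu\le C\mu^\delta\br\xi^\delta w_\mu .
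\]
For $\mu>0$ we have $\partial_\mu G_V=-G_V\Op(\partial_\mu a_\mu)G_V$. The factor $\br\xi^\delta$ is absorbed by Lemma \ref{reg}. With (\ref{q}) and (\ref{insert}) we obtain
\begin{equation}\label{dmu}
|\mu\partial_\mu\Phi(r;\mu)|\le C\mu^\delta(r+1/r)^C .
\end{equation}

Next we show that $\Phi(r;\mu)$ is continuous at $\mu=0$. Let $f_\mu\to f_0$ in the Schwartz space and put $u_\mu=G_{r\Omega}(a_\mu)f_\mu$. The norms $\|u_\mu\|_{w_\mu}$ are bounded, so $u_\mu$ is bounded in $H^{-s_0}$. Let $u$ be a weak limit point as $\mu\to0$. It is supported in $r\overline\Omega$ and satisfies $\Op(a_0)u=f_0$ in $r\Omega$. Along the subsequence the Fourier transforms converge pointwise, so $u\in H^s$ by Fatou's lemma. For a bounded Lipschitz domain $V$, the space $C_c^\iy(V)$ is dense in the space of all $H^s$ distributions supported in $\overline V$ \cite[Theorem 3.29]{Mc}. Hence $u=G_{r\Omega}(a_0)f_0$. Continuity follows from (\ref{q}) and (\ref{insert}) by dominated convergence.

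Integrating (\ref{dmu}) now gives $|\Phi(r;\mu)-\Phi(r;0)|\le C\mu^\delta(r+1/r)^C$. Therefore
\[
\Big|\sum_{k=0}^d\big(c_k(\mu)-c_k(0)\big)r^{d-k}\Big|\le C(\mu^\delta r^C+r^{-1}),\qquad r\ge1 .
\]
Use this at $r=j\mu^{-\delta/(C+1)}$, $j=1,\dots,d+1$, and invert a Vandermonde matrix. This gives the first estimate, with a smaller $\delta$. It follows that $|\Psi(r;\mu)-\Psi(r;0)|\le C\mu^\delta(r+1/r)^C$. A weighted geometric mean of this bound and (\ref{Psib}) gives the second estimate.

Finally, for a fixed frame the sets $V_\eps-tn$ of Section \ref{s31} are cone sets with a common basis. The argument for (\ref{dmu}) shows that $\mu\partial_\mu Q=O(\mu^\delta)$, uniformly in $\eps$, $t$ and the frame. So the functions $Q$ for two parameters $0<\mu'<\mu$ differ by $O(\mu^{\delta/2}\br t^{-\iy})$. By (\ref{interp}) the same is true of their $\eps$-derivatives of order at most $d$, with a smaller power of $\mu$.
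\end{proof}

We can now define
\begin{equation}\label{kD}
\kappa=-c_d(0),\qquad \log\mathcal D=-\int_0^\iy\Psi(r;0)\,\frac{dr}{r}.
\end{equation}
Both quantities depend only on $\sigma_*$ and $\Omega$.

\begin{theorem}\label{rel}
The determinant $\Delta_R(\sigma:\sigma_1)$ is nonzero. For $R\ge1$,
\begin{align}
\log\Delta_R(\sigma:\sigma_1)&=-\sum_{k<d}R^{d-k}\int_0^1c_k(\mu)\mu^{d-k-1}d\mu+H(R),\label{rel1}\\
H(R)&=-\int_{1/R}^1c_d(\mu)\frac{d\mu}\mu-\int_0^R\Psi(r;r/R)\frac{dr}r .\label{rel2}
\end{align}
Moreover,
\begin{equation}\label{rel3}
H(R)=\kappa\log R-\int_0^1\big(c_d(\mu)-c_d(0)\big)\frac{d\mu}\mu+\log\mathcal D+O(R^{-\delta}).
\end{equation}
\end{theorem}
\begin{proof}
Integrate (\ref{flow}) from $\mu$ to $1$ and let $\mu\to0$. The determinants converge because $\sigma_\mu-\sigma\to0$ in $L^1$, and the integral converges by Lemma \ref{small}. Thus
\[
\Delta_R(\sigma:\sigma_1)=\exp\Big(-\int_0^1\Phi(\mu R;\mu)\,\frac{d\mu}\mu\Big).
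\]
Inserting (\ref{Psi}) gives (\ref{rel1}) and (\ref{rel2}). By Lemma \ref{holder}, replacing $\Psi(r;r/R)$ by $\Psi(r;0)$ causes an error of at most
\[
CR^{-\delta}\int_0^\iy r^\delta(r+1/r)^{-2\delta}\,\frac{dr}r=O(R^{-\delta}).
\]
The integral of $\Psi(r;0)/r$ over $r>R$ is $O(R^{-\delta})$ by (\ref{Psib}). The integral of $(c_d(\mu)-c_d(0))/\mu$ over $\mu<1/R$ is $O(R^{-\delta})$ by Lemma \ref{holder}. This proves (\ref{rel3}).
\end{proof}

If $\sigma$ is a Fisher-Hartwig symbol, Corollary \ref{widom} applies to each $\sigma_\mu$. Integrating (\ref{flow}) and comparing coefficients, we find
\begin{equation}\label{Cmu}
C_k(\sigma_\mu)=C_k(\sigma_1)-\int_\mu^1c_k(u)\,u^{d-k-1}\,du .
\end{equation}
So for $k<d$ the coefficients of the smoothed symbols converge as $\mu\to0$, whereas
\begin{equation}\label{Cd}
C_d(\sigma_\mu)=\kappa\log(1/\mu)+O(1).
\end{equation}

\section{Further calculations}\label{s5}

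\subsection{Trace determination}

In this subsection and the next, $\Omega$ is the unit ball and $N=1$. By Theorem \ref{rel} with $s'=s$, the positive form with symbol $|\xi|^{2s}$ is invertible on the space of $H^s$ distributions supported in $R\overline\Omega$. For compactly supported radial $b$ with $|\xi|^{2s}b\in L^1$, put
\[
T(R;b)=\Phi\big(R;|\xi|^{2s},|\xi|^{2s}b\big).
\]
Using the form as inner product, we see that $T(R;b)$ is the trace of the compression of multiplication by $b$ to the closed subspace
\[
\mathcal E_R=\{|\xi|^s\hat u:\ u\in H^s,\ \operatorname{supp}u\subset R\overline\Omega\}\subset L^2(\R^d).
\]
In particular $T(2R;b)=T(R;b(\cdot/2))$.

We need three known facts, valid for $\nu>-1$.

First, the Paley-Wiener theorem for the Hankel transform \cite[Section 50]{dB}. The unitary transform with kernel $\sqrt{xt}J_\nu(xt)$ maps $L^2[0,R]$ onto the set of all functions $t^{\nu+1/2}\phi(t)$ in $L^2(\R_+)$ with $\phi$ even, entire, and of exponential type at most $R$.

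Second, \cite[Proposition 5.1]{BE}. If $b$ is smooth and compactly supported on $[0,\iy)$, then
\begin{equation}\label{BEtr}
\trace B_R^\nu(b)=\frac R\pi\int_0^\iy b(t)\,dt-\frac\nu2\,b(0)+o(1).
\end{equation}

Third, the Weber-Schafheitlin integral \cite[Section 13.41]{Wa}. For $1<\Re z<2\nu+2$,
\begin{equation}\label{WS}
\int_0^\iy y^{1-z}J_\nu(y)^2dy=\frac{\Gamma(\frac{z-1}2)}{2\sqrt\pi\,\Gamma(\frac z2)}\,M_\nu(z),\qquad M_\nu(z)=\frac{\Gamma(\nu+1-\frac z2)}{\Gamma(\nu+\frac z2)}.
\end{equation}

In the next proof the singularity acts as a shift of the Bessel parameter. This phenomenon also appears in \cite{BK}.

\begin{proposition}\label{trace}
Let $b$ be radial, smooth, compactly supported, and constant near the origin. Then, for certain constants $t_k$,
\[
T(R;b)=\sum_{k<d}t_kR^{d-k}-\tfrac12\,b(0)P(s)+o(1).
\]
\end{proposition}
\begin{proof}
Decompose $\mathcal E_R$ under rotations, and let $Y$ be a homogeneous harmonic polynomial of degree $\ell$. By the Paley-Wiener-Schwartz theorem, the component belonging to $Y$ consists of the square integrable functions $|\xi|^sY(\xi)\phi(|\xi|)$ with $\phi$ even, entire, and of type at most $R$. The square of the norm is a constant times $\int_0^\iy|\phi|^2t^{2\nu_\ell+1}dt$, where
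\[
\nu_\ell=\ell+s+d/2-1>-1 .
\]
The first fact therefore gives
\[
T(R;b)=\sum_{\ell\ge0}m_\ell\trace B_R^{\nu_\ell}(b),\qquad \sum_{\ell\ge0}m_\ell x^\ell=\frac{1+x}{(1-x)^{d-1}} .
\]

Choose $\ell_0\ge1$ with $2\nu_{\ell_0}>d$, and let $T'(R)$ be the sum over $\ell\ge\ell_0$. We have $\trace B^\nu_R(b)=\int_0^\iy b(t)t^{-1}\int_0^{Rt}yJ_\nu(y)^2dy\,dt$. Hence (\ref{WS}) gives, with absolute convergence for $d<\Re z<d+1$,
\begin{equation}\label{mel}
\int_0^\iy T'(R)R^{-z-1}dR=\tilde b(z)\,\frac{\Gamma(\frac{z-1}2)}{4\sqrt\pi\,\Gamma(1+\frac z2)}\,S(z),
\end{equation}
where $\tilde b(z)=\int_0^\iy b(t)t^{z-1}dt$ and $S(z)=\sum_{\ell\ge\ell_0}m_\ell M_{\nu_\ell}(z)$. The function $\tilde b$ decays rapidly on vertical lines. Its only pole is at $0$, with residue $b(0)$. In $\Re z>-1$ the middle factor has only a simple pole at $1$, and its value at $0$ is $-1/2$.

Gauss's summation formula for ${}_2F_1$ at $1$ states that, for $j\ge1$ and $\Re z>j+1$,
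\begin{equation}\label{gauss}
\sum_{n\ge0}\binom{n+j-1}{n}M_{\nu+n}(z)=\frac{\Gamma(\nu+1-\frac z2)}{\Gamma(\nu-j+\frac z2)\,(z-2)\cdots(z-j-1)} .
\end{equation}
For $\ell\ge1$ the multiplicity $m_\ell$ is a polynomial in $\ell$ of degree $d-2$. So $S$ is a linear combination of the sums (\ref{gauss}) with $\nu=\nu_{\ell_0}$ and $1\le j\le d-1$. It continues to $\Re z<d+1$, has at most simple poles at $2,\dots,d$, and grows polynomially in vertical strips.

The sum over all $\ell\ge0$ consists of the two sums (\ref{gauss}) with $j=d-1$ and $\nu=\nu_0,\nu_0+1$. Its continuation has at $z=0$ the value
\[
\frac{(-1)^{d-1}}{d!}\left(\frac{\Gamma(s+\frac d2)}{\Gamma(s-\frac d2)}+\frac{\Gamma(s+\frac d2+1)}{\Gamma(s-\frac d2+1)}\right)=P(s).
\]
Since $M_\nu(0)=\nu$, we get $S(0)=P(s)-\sum_{\ell<\ell_0}m_\ell\nu_\ell$.

Invert (\ref{mel}) and move the contour to $\Re z=-1/2$. This expresses $T'(R)$ as a polynomial with constant term $-\frac12b(0)S(0)$, plus $O(R^{-1/2})$. Adding the terms with $\ell<\ell_0$ by means of (\ref{BEtr}) completes the proof.
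\end{proof}

\subsection{The exponent for the ball}

\begin{proposition}\label{ball}
Let $\kappa(s)$ be the number in (\ref{kD}) for the unit ball and $\sigma_*=|\xi|^{2s}$. Then $\kappa$ is differentiable on $(-d/2,\iy)$ and $\kappa'=P$.
\end{proposition}
\begin{proof}
Put $b=\log(|\xi|^2/[\xi]^2)$ and $\sigma^\eps=|\xi|^{2s}e^{\eps b}$ for small real $\eps$. Section \ref{s4} applies to $\sigma^\eps$, uniformly in $\eps$, with exponent $s+\eps$ at the origin and exponent $s$ at infinity. Let $F(\eps,R)=\log\Delta_R(\sigma^\eps:\sigma^0)$. Then $\partial_\eps F(0,R)=T(R;b)$, and
\[
F(\eps,R)=\log\Delta_R(\sigma^\eps:\sigma^\eps_1)-\log\Delta_R(\sigma^0:\sigma^0_1)+\int_0^\eps\Phi(R;\sigma_1^\eta,\partial_\eta\sigma_1^\eta)\,d\eta .
\]
By Theorem \ref{rel} and Proposition \ref{exp},
\begin{gather}
F(\eps,2R)-F(\eps,R)=\sum_{k<d}F_k(\eps)R^{d-k}+X(\eps,R),\label{X1}\\
X(\eps,R)=\big(\kappa(s+\eps)-\kappa(s)\big)\log2+O(R^{-\delta}),\label{X2}
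\end{gather}
uniformly in $\eps$. Clearly $X(0,R)=0$.

We estimate the $\eps$-derivatives of $X$. The rescaled symbols are
\[
a^\eps_\mu=[\xi]^{2s}\Big((1-\psi)\big([\xi]/[\mu\xi]\big)^{2\eps}+\psi\,[\xi]^{2\eps}\Big).
\]
The function $\log([\xi]/[\mu\xi])$ is $O(\log(2/\mu))$, and its derivatives of order $|\gamma|\ge1$ are $O(\br\xi^{-|\gamma|})$. Hence the family $(a_\mu^\eps,g_\mu^\eps)$ stays bounded, with unchanged weights, if $\eps$ is moved into the complex plane by at most $c/\log(2/\mu)$. By Cauchy's estimates, the first two $\eps$-derivatives of $c_k(\mu)$ are $O(\log^2(2/\mu))$. Those of $\Psi(r;\mu)$ satisfy (\ref{Psib}) with the same additional factor. The pairs $(\sigma_1^\eta,\partial_\eta\sigma_1^\eta)$ form a bounded analytic family on a fixed disc. It follows from (\ref{rel1}) and (\ref{rel2}) that the $F_k$ are twice differentiable and that
\[
|\partial_\eps X|+|\partial_\eps^2X|\le C\log^3R,\qquad R\ge2 .
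\]

Differentiate (\ref{X1}) at $\eps=0$. The left side becomes $T(R;b_2)$ with $b_2=b(\cdot/2)-b$. This function is smooth, has compact support, and equals $-2\log2$ near the origin, so Proposition \ref{trace} applies. Since $\partial_\eps X(0,R)=O(\log^3R)$, the positive powers of $R$ on the two sides agree. Hence $\partial_\eps X(0,R)=P(s)\log2+o(1)$.

Now take $R=|\eps|^{-2/\delta}$. Taylor's formula gives $X(\eps,R)=\eps P(s)\log2+o(\eps)$, and the error in (\ref{X2}) is $O(\eps^2)$. The assertion follows.
\end{proof}

\subsection{A curvature coefficient in dimension three}

Let $d=3$, let $\partial\Omega$ be smooth, and let $b\in C_c^\iy$ be real and radial. By Proposition \ref{exp}, the density of $C_3(e^b)$ is an $O(2)$-invariant polynomial of weight two. The reflection $y'\mapsto-y'$ excludes third derivatives of $f$. So the density is a combination of $k_1k_2$ and $(k_1-k_2)^2$. Since $\int k_1k_2\,dS=4\pi\chi(\Omega)$, we have
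\begin{equation}\label{C3}
C_3(e^b)=\Gamma_1(b)\,\chi(\Omega)+\Gamma_2(b)\int_{\partial\Omega}(k_1-k_2)^2\,dS
\end{equation}
with $\Gamma_1,\Gamma_2$ independent of $\Omega$. We compute $\Gamma_2$ by the loop expansion and cyclic argument of Kac \cite{Kac} and Spitzer \cite{Sp}.

\begin{lemma}\label{will}
$\displaystyle\Gamma_2(b)=-\frac\pi{64}\int_0^\iy r^5\,b^\vee(r)^2\,dr$.
\end{lemma}
\begin{proof}
The function $\Gamma_2(tb)$ is real analytic in $t$. We may therefore assume that $\varrho=(e^b-1)^\vee$ satisfies $\|\varrho\|_{L^1}<1$. Then
\[
\log\det W_R(e^b)=\sum_{n\ge1}\frac{(-1)^{n+1}}n\int\big|\{y:\ y+S_j\in R\Omega\mbox{ for all }j\}\big|\,d\pi_n .
\]
Here $S_0=S_n=0$ and $d\pi_n=\prod_{j=1}^n\varrho(S_j-S_{j-1})\,dS_1\cdots dS_{n-1}$. Every absolute moment of $\max_j|S_j|$ under $\pi_n$ decays exponentially in $n$. We write $S_j=(S_j',Z_j)\in\R^2\times\R$.

Let $\Omega_0$ agree with $\{y_3>0\}$ in a ball about the origin, and let $f\in C_c^\iy(\R^2)$, $f\ne0$, be supported well inside that ball. For small $\eta$, let $\Omega_\eta$ be obtained by replacing the flat piece of the boundary with $y_3=\eta f(y')$. By (\ref{C3}), the change of $C_3$ is
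\begin{equation}\label{dC3}
\eta^2\,\Gamma_2(b)\int(\Delta f)^2+O(\eta^3).
\end{equation}

Loops of diameter more than $cR$ contribute $O(R^{-\iy})$. For the others, the change of volume is the same as for the infinite graph. Put $\eps=1/R$ and $v_j=(f(y+\eps S_j')-f(y))/\eps$ for $y\in\R^2$. The change of $\log\det W_R$ is then a multiple of $R^3$ plus $R^2\mathcal N(\eta,\eps)+O(R^{-\iy})$, where
\[
\mathcal N(\eta,\eps)=\sum_{n\ge2}\frac{(-1)^n}n\int_{\R^2}\int\Big(\max_j(\eta v_j-Z_j)-\max_j(-Z_j)\Big)\,d\pi_n\,dy .
\]
This function is smooth near $(0,0)$. Indeed, shifting $Z_j$ by $\eta v_j$ in the first maximum moves the parameters into the arguments of the Schwartz function $\varrho$. A fixed number of derivatives affects boundedly many factors and costs a power of $n$. For fixed $S'$, the variable $y$ is confined to a set of measure $O(n)$. The differentiated series therefore converge uniformly. Consequently the coefficient of $\eta^2$ in (\ref{dC3}) is the Taylor coefficient of $\eta^2\eps^2$ in $\mathcal N$.

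In the sense of distributions in $Z$, the coefficient of $\eta^2$ in $\max_j(\eta v_j-Z_j)$ is
\[
\frac14\sum_{i\ne j}(v_i-v_j)^2\,\delta_0(Z_i-Z_j)\,\one_{Z_i=\min Z},\qquad 0\le i,j<n .
\]
Cyclic relabelling allows us to take $i=0$ and cancels the factor $1/n$. The loop then splits into a path of $n_1$ steps from $0$ to a point $(z,0)$ and a path of $n_2=n-n_1$ steps back. Both stay above height zero. For almost every path from $0$ to $(z,0)$, exactly one cyclic permutation of its steps has this property. So the first path has total weight $\varrho^{*n_1}(z,0)/n_1$, and similarly for the second. Since $\sum_{n\ge1}(-1)^{n+1}\varrho^{*n}/n=b^\vee$, the coefficient of $\eta^2$ in $\mathcal N$ is
\[
\frac1{4\eps^2}\int_{\R^2}\int_{\R^2}\big(f(y+\eps z)-f(y)\big)^2\,b^\vee(|z|)^2\,dy\,dz .
\]
The coefficient of $\eps^4$ in the $y$-integral is $-\frac1{12}\int((z\cdot\nabla)^2f)^2$. Its average over the direction of $z$ is $-\frac1{32}|z|^4\int(\Delta f)^2$. Hence $\Gamma_2(b)=-\frac1{128}\int_{\R^2}|z|^4b^\vee(|z|)^2dz$, as claimed.
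\end{proof}

\subsection{Zeta determinant calculation}\label{s54}

Let $\sigma_*$ and $A$ be as in Theorem \ref{t3}. We use the notation of Section \ref{s4} with $\mu=0$. Then $a_0$ is Hermitian, $a_0\ge2\lambda_0I$ for some $\lambda_0>0$, and $g_0=2sa_0-\xi\cdot\nabla a_0$. Let $\mathcal A_r$ be the selfadjoint operator on $L^2(r\Omega)$ given by the form with symbol $a_0$. Let $\mathcal G_r$ be the compression of $\Op(g_0)$ to that space, and put
\[
\Theta(r,u)=\trace\big(e^{-u\mathcal A_r}\mathcal G_r\big),\qquad \omega(u)=(1+|\log u|)e^{-\lambda_0u}.
\]

\begin{lemma}\label{theta}
For all $r,u>0$,
\[
\Theta(r,u)=\sum_{k<d}\theta_k(u)r^{d-k}+\theta_d(u)\one_{r>1}+\Xi(r,u),
\]
where $|\theta_k|\le C\omega(u)$ and $|\Xi|\le C\omega(u)\min(r,1/r)$. Moreover,
\[
\int_0^\iy\theta_k(u)\,du=c_k(0),\qquad\int_0^\iy\Xi(r,u)\,du=\Psi(r;0).
\]
If $\partial\Omega$ is smooth and $k\ge1$, then $\theta_k(u)$ is local of weight $k-1$, with coefficients $O(\omega(u))$.
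\end{lemma}
\begin{proof}
Let $\mathcal C$ consist of the two rays $z=\lambda_0+\rho e^{\pm i\pi/4}$, $\rho\ge0$. With the appropriate orientation,
\[
\Theta(r,u)=\frac1{2\pi i}\int_{\mathcal C}e^{-uz}\,\Phi\Big(r;\frac{a_0-z}{|z|},g_0\Big)\frac{dz}{|z|}.
\]
The pairs under the integral form a bounded family, with $\alpha=\pm3\pi/8$ and the weights $(\br\xi^{2s}+|z|)/(1+|z|)\ge1$. Also $\int_{\mathcal C}|e^{-uz}|\,|dz/z|\le C\omega(u)$. Proposition \ref{exp} and Lemma \ref{small} now give the expansion, the bounds and the locality. The two integral identities follow by comparing coefficients in $\int_0^\iy\Theta(r,u)\,du=\Phi(r;0)$.
\end{proof}

\begin{proposition}\label{heat}
For $t>0$,
\[
\trace e^{-tA}=\int_0^\iy tr^{2s}\,\Theta(r,tr^{2s})\,\frac{dr}r .
\]
\end{proposition}
\begin{proof}
Jensen's inequality, applied to the eigenfunctions, gives $\trace e^{-tA}\le(2\pi)^{-d}|\Omega|\int\tr e^{-t\sigma_*}d\xi<\iy$. Let $A_r$ be the operator on $L^2(\Omega)$ with symbol $r^{2s}a_0(\xi/r)$. The difference $A_r-A$ is of trace class. In the trace norm it is continuously differentiable in $r$ and tends to zero as $r\to0$. Since $A_r\ge c(A+r^{2s})$, we have $\trace e^{-tA_r}\to0$ as $r\to\iy$.

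A dilation takes $A_r$ to $r^{2s}\mathcal A_r$ and $r\partial_rA_r$ to $r^{2s}\mathcal G_r$. By Duhamel's formula,
\[
r\partial_r\trace e^{-tA_r}=-tr^{2s}\,\Theta(r,tr^{2s}).
\]
Integration from $0$ to $\iy$ gives the assertion.
\end{proof}

\section{Proof of the main results}\label{s6}

\begin{proof}[Proof of Theorem \ref{t1}]
We have $\det W_R(\sigma)=\det W_R(\sigma_1)\,\Delta_R(\sigma:\sigma_1)$. Corollary \ref{widom}, Theorem \ref{rel} and (\ref{Cmu}) give (\ref{main}) with $E=e^L\mathcal D$. Here $\kappa$ and $\mathcal D$ are given by (\ref{kD}), and
\[
C_k=\lim_{\mu\to0}C_k(\sigma_\mu),\qquad L=C_d(\sigma_1)-\int_0^1\big(c_d(\mu)-c_d(0)\big)\frac{d\mu}\mu .
\]
The formula for $c_0$ shows that $C_0(\sigma_\mu)=(2\pi)^{-d}|\Omega|\int\tr\log\sigma_\mu\,d\xi$, with the principal logarithm. This converges to the stated value of $C_0$. If $\partial\Omega$ is smooth, then $C_k$ and $\kappa$ are local by Proposition \ref{exp}. The integral in $L$ converges at the level of densities by Lemma \ref{holder}, so $L$ is local as well.
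\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For $s=0$ we have $g_0=0$, and hence $\kappa=0$. So (a) follows from Proposition \ref{ball}; the radius is irrelevant because $\kappa$ is local of weight $d-1$. For $d=2$ the exponent is a multiple of $\chi(\Omega)$, and $P(s)=-s^2$. This gives (b).

For (c) let $b=\log(|\xi|^2/[\xi]^2)$ and $\sigma=e^{sb}$. For small $\mu$ we have $\sigma_\mu=e^{sb_\mu}$ with $b_\mu=b-b(\cdot/\mu)\in C_c^\iy$. In $\R^3$, the inverse Fourier transform of $\log|\xi|^2$ equals $-1/(2\pi|x|^3)$ away from the origin, and that of $\log[\xi]^2$ decays rapidly at infinity. So $\phi(r)=r^3b^\vee(r)$ is $O(r^3)$ at zero and tends rapidly to $-1/(2\pi)$ at infinity. By Lemma \ref{will},
\[
\Gamma_2(sb_\mu)=-\frac{\pi s^2}{64}\int_0^\iy\big(\phi(r)-\phi(\mu r)\big)^2\,\frac{dr}r=-\frac{s^2}{256\pi}\log\frac1\mu+O(1).
\]
The number $\Gamma_1(sb_\mu)$ is the value of $C_3(\sigma_\mu)$ for the ball. By (\ref{Cd}) and (a) it equals $(s^4/12-s^2/24)\log(1/\mu)+O(1)$. Now (\ref{C3}) and (\ref{Cd}) give (c).
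\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Insert Lemma \ref{theta} into Proposition \ref{heat}, and substitute $u=tr^{2s}$ in the terms containing $\theta_k$. With $h_k=\frac1{2s}\int_0^\iy u^{(d-k)/2s}\theta_k(u)\,du$ we obtain
\begin{gather*}
\trace e^{-tA}=\sum_{k<d}h_kt^{(k-d)/2s}+Z(t),\\
Z(t)=\frac1{2s}\int_t^\iy\theta_d(u)\,du+\int_0^\iy tr^{2s}\,\Xi(r,tr^{2s})\,\frac{dr}r .
\end{gather*}
Fix $0<\delta<\min(1,1/(2s))$. Since $u\omega(u)\le Cu^{\pm\delta}$, the last integral is $O(\min(t^\delta,t^{-\delta}))$. Hence $Z(t)=h_d+O(t^\delta)$ as $t\to0$, and $Z(t)=O(t^{-\delta})$ as $t\to\iy$. By Lemma \ref{theta}, $h_d=c_d(0)/(2s)=-\kappa/(2s)$, and the $h_k$ with $k\ge1$ are local if $\partial\Omega$ is smooth.

The continuation of $\zeta$ follows by taking the Mellin transform. For $0<\Re z<\delta$ it is given by
\begin{align*}
\Gamma(z)\zeta(z)&=\int_0^\iy t^{z-1}Z(t)\,dt\\
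&=\frac1{2sz}\int_0^\iy u^z\theta_d(u)\,du+\int_0^\iy\!\!\int_0^\iy u^zr^{-2sz}\,\Xi(r,u)\,du\,\frac{dr}r .
\end{align*}
The double integral is analytic near $z=0$. By Lemma \ref{theta} and (\ref{kD}), its value there is $-\log\mathcal D$. With Euler's constant $\gamma_E$ we have $1/\Gamma(z)=z+\gamma_Ez^2+O(z^3)$. Thus $\zeta$ is regular at $0$, and
\[
\log\mathcal D=-\zeta'(0)+\frac1{2s}\int_0^\iy(\gamma_E+\log u)\,\theta_d(u)\,du .
\]
If $\partial\Omega$ is smooth, the last term is local of weight $d-1$ and can be absorbed into $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c4}]
Let $\mathcal K$ be the closed convex hull in the statement. It is compact and contains $0$. Choose a convex contour around $\mathcal K$ within the domain of $F$. For $z$ on the contour, the compact convex set $1-\mathcal K/z$ contains $1$ and stays away from $0$. So $I-a/z$ is a Fisher-Hartwig symbol with $s=0$, uniformly in $z$.

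The logarithm in the proof of Theorem \ref{t1} was defined along a path of sectorial symbols starting at $I$. It is therefore the trace of the principal logarithm of $W_R(I-a/z)$, and
\[
\trace F\big(W_R(I+a)-I\big)=-\frac1{2\pi i}\oint F'(z)\,\log\det W_R(I-a/z)\,dz .
\]
The expansion of $\log\det W_R(I-a/z)$ is uniform in $z$, so it can be integrated term by term.
\end{proof}

\end{document}
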